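\documentclass[preprint,12pt]{elsarticle}
\biboptions{sort&compress}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Diff}{\mathfrak{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{frontmatter}
\title{An iterative process for maximal orders and factorization of polynomials over $p$-adic fields in $\NC$}
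\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that polynomials can be factored over the field of $p$-adic numbers in deterministic $\NC$ for every fixed prime $p$, and more generally for $p$ given in unary. For $p$ given in binary, the problem reduces in $\NC$ to factorization over $\F_p$. We also prove that the $p$-maximal order of a number field can be computed in $\NC$ for every prime $p$. No assumption is made on the ramification. The main tool is an iteration on orders which determines the maximal order of an algebra of degree $n$ in $O(\log^3 n)$ steps, whatever the discriminant.
\end{abstract}
\end{frontmatter}

\section{Introduction}
\label{sec:intro}

We study the parallel complexity of two problems attached to a prime $p$ and a polynomial $f\in\Z[x]$. The first is to find, to a prescribed precision, the factorization
\begin{equation}\label{eq:factorization}
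f=f_1f_2\cdots f_\ell
\end{equation}
into irreducible polynomials over the $p$-adic field $\Q_p$. The second is to find a basis of the maximal order of $\Q_p[x]/(f)$. These are the local steps in the computation of prime ideals and of the ring of integers of a number field.

Sequential algorithms for both problems are well developed. Maximal orders are found in polynomial time by the method of Zassenhaus \cite{Zas67} (see Buchmann and Lenstra \cite{BL94}). Chistov \cite{Chi91} showed that \eqref{eq:factorization} can be found in polynomial time, given factorization over finite fields. Further algorithms and better bounds are due to
Cantor and Gordon \cite{CG00},
Pauli \cite{Pau01},
Gu\`ardia, Montes and Nart \cite{GMN12},
Bauch, Nart and Stainsby \cite{BNS13} and
Poteaux and Weimann \cite{PW22,PW24}.
Surveys of polynomial factorization can be found in \cite{Kal92,BDS25}.

Recall that $\NC$ is the class of problems solved by logspace-uniform Boolean circuits of polynomial size and polylogarithmic depth. Factorization is in $\NC$ over finite fields of small characteristic (von zur Gathen \cite{Gat84}, Mulmuley \cite{Mul87}) and over the real and complex numbers (Neff \cite{Nef94}). For the other completions of $\Q$ the question has remained open. To our knowledge, no $\NC$ algorithm was known even for deciding irreducibility over $\Q_2$.

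The difficulty is that the known methods proceed through many dependent rounds. The method of Zassenhaus needs $h$ rounds already for $x^2-p^{2h+1}$. The methods based on Newton polygons improve an approximate factor by successive refinements. Approximate roots avoid these refinements when $p$ exceeds the degree, but they are not available in general for small $p$ (see \cite{PW22,PW24,AGN22}).

From now on, $f\in\Z[x]$ is a monic square-free polynomial of degree $n\ge2$. We write $\Omega$ for an algebraic closure of $\Q_p$, $v$ for its valuation with $v(p)=1$, and $\cZ\subset\Omega$ for the set of zeros of $f$. For a field $K\subset\Omega$ we put
\[
A_K=K[x]/(f).
\]
We identify $y\in A_\Omega$ with the function $\alpha\mapsto y(\alpha)$ on $\cZ$. The maximal order of $A_{\Q_p}$ is
\[
\cM=\{y\in A_{\Q_p}: v(y(\alpha))\ge0\ \text{ for all }\alpha\in\cZ\}.
\]
A \emph{$p$-integral basis} is a $\Z_p$-basis of $\cM$ consisting of elements of $A_\Q$.

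We prove two main results. A $p$-integral basis can be computed in $\NC$ for every prime $p$ given in binary (Theorem~\ref{thm:basis}). The factorization \eqref{eq:factorization} can be computed in $\NC$ for $p$ given in unary, and in $\NC$ with an oracle for factorization over $\F_p$ for $p$ given in binary (Theorem~\ref{thm:factor}). The circuits have polynomial size with a large exponent, which we do not try to reduce.

The contents of the remaining sections are as follows.

In Section~\ref{sec:prelim}, we fix notation and recall known facts about local fields and parallel computation.

In Section~\ref{sec:enlarge}, we define an operator $T$ on orders over an auxiliary cyclotomic field and prove a general theorem on how much it enlarges an order. The operator adjoins elements of the root closure in the sense of Roberts \cite{Rob08}. In characteristic $p$, the Frobenius map was used to compute integral closures by Leonard and Pellikaan \cite{LP03} and by Singh and Swanson \cite{SS09}. The cyclotomic field enters through an explicit form of an estimate of Tate \cite{Tat67}.

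In Section~\ref{sec:ineq}, we attach to each cluster of zeros a short chain of polynomials and prove inequalities for their coefficients. The chain is a variant of the descent through derivatives used by Ax \cite{Ax70}.

In Section~\ref{sec:conv}, we construct an initial order from these chains. We prove that $O(\log^3n)$ iterations of $T$ suffice to determine $\cM$.

In Section~\ref{sec:parallel}, we carry out the whole process in $\NC$. We compute with all zeros at once inside $A_\Q$, as in dynamic evaluation \cite{DDD85} and in the work of Andrews and Wigderson \cite{AW24}, but our case distinctions depend on valuations.

In Section~\ref{sec:factor}, we deduce the factorization theorem and apply it to prime decomposition, to finite extensions of $\Q_p$ and to the isomorphism problem for $p$-adic fields.

\section{Preliminaries}
\label{sec:prelim}

For $a,b\in\Omega$, the congruence $a\equiv b\pmod{p^P}$ means $v(a-b)\ge P$. It is understood valuewise for elements of $A_\Omega$ and coefficientwise for polynomials in a further variable. The indicator function of $U\subset\cZ$ is denoted by $\one_U$.

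For a field $\Q_p\subset K\subset\Omega$, let $\oo_K$ be its valuation ring. A function $y$ on $\cZ$ belongs to $A_K$ if and only if $y(\sigma\alpha)=\sigma(y(\alpha))$ for all $\sigma\in\Gal(\Omega/K)$. Let $\cM_K$ be the ring of elements of $A_K$ with integral values, and let $\oo_K[x]$ denote the subring of $A_K$ generated by $\oo_K$ and $x$. We fix a positive integer $\delta\ge v(\disc f)$, so that
\begin{equation}\label{eq:delta}
p^\delta\cM_K\subset\oo_K[x]\subset\cM_K .
\end{equation}
By Hadamard's inequality, we can take for $\delta$ a polynomial in the length of the input. We also put
\[
k=1+\lfloor\log_2n\rfloor .
\]
Let $\cG$ be the set of rational numbers in $[-2,\delta+1]$ with denominator at most $n^2$, and let $\cG_+$ be its nonnegative part. We often use the fact that the valuation of a nonzero element of degree at most $d$ over $\Q_p$ has denominator at most $d$.

\begin{definition}[cf.\ \cite{DDMM23}]
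A \emph{cluster} is a set of the form
\[
\Gamma(\alpha,r)=\{\beta\in\cZ:v(\beta-\alpha)\ge r\}\qquad(\alpha\in\cZ).
\]
If $|\Gamma|\ge2$, the \emph{depth} $r(\Gamma)$ is the minimum of $v(\alpha-\beta)$ over $\alpha,\beta\in\Gamma$, and the \emph{children} of $\Gamma$ are the classes of the relation $v(\alpha-\beta)>r(\Gamma)$ on $\Gamma$. If $|\Gamma|=1$, we put $r(\Gamma)=\delta+1$.
\end{definition}

Two clusters are either nested or disjoint. The clusters form a tree with root $\cZ$ whose leaves are the singletons. We have $r(\Gamma)\in\cG_+$, and $\Gamma=\Gamma(\alpha,r(\Gamma))$ for every $\alpha\in\Gamma$.

Let $H=\sum_l b_lt^l\in\Omega[t]$ be nonzero and $s\in\Q$. We denote by $W_s(H)$ the monic factor of $H$ formed by the zeros of valuation at least $s$, with their multiplicities, and by $w_s(H)$ its degree. We write
\[
H^{[j]}=H^{(j)}/j!=\sum_l\binom lj b_lt^{l-j}.
\]
The first proposition is the usual theorem on Newton polygons, and the second follows from Kummer's theorem on binomial coefficients.

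\begin{proposition}\label{prop:newton}
The number $w_s(H)$ is the largest index $l$ at which $v(b_l)+ls$ is minimal. If all zeros of $H$ have valuation at most $s$, then the minimum is attained at $l=0$.
\end{proposition}

\begin{proposition}\label{prop:binomial}
Let $l\ge1$ and $q=p^{v(l)}$. Then $\binom lq$ is prime to $p$. If $l\ge p$ is a power of $p$, then $v\bigl(\binom{l}{l/p}\bigr)=1$.
\end{proposition}

We denote differents by $\Diff$, and the ramification groups of a Galois group $G$ by $G_i$ in the lower numbering and $G^u$ in the upper numbering.

\begin{proposition}[{\cite[Chapters III and IV]{Ser79}}]\label{prop:serre}
Let $K'/\Q_p$ be a finite Galois extension with group $G$, and let $K$ be the fixed field of a subgroup $G'$.
\begin{enumerate}[(i)]
\item $v(\Diff_{K'/\Q_p})=v(\Diff_{K'/K})+v(\Diff_{K/\Q_p})$.
\item $v(\Diff_{K/\Q_p})<1+\log_p[K:\Q_p]$.
\item $v(\Diff_{K'/K})=|G_0|^{-1}\sum_{i\ge0}(|G_i\cap G'|-1)$.
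\item If $K/\Q_p$ is Galois, then $G^u$ maps onto $\Gal(K/\Q_p)^u$.
\item If $K$ is generated by a primitive $p^h$-th root of unity, then the group $\Gal(K/\Q_p)^u$ has order $(p-1)p^{h-1}$ for $-1<u\le0$ and order $p^{h-\lceil u\rceil}$ for $0<u\le h$.
\end{enumerate}
\end{proposition}

Rational numbers are stored as fractions which need not be reduced. Degrees, exponents and precisions are given in unary.

\begin{proposition}[\cite{BCH86,BCP83,Ber84,BGH82,Mul87}]\label{prop:NC}
The following problems are in $\NC$.
\begin{enumerate}[(i)]
\item Iterated sums and products of integers, and division with remainder.
\item Iterated products and characteristic polynomials of matrices whose entries are rational polynomials in a bounded number of variables.
\item Rank, kernel and solution of linear systems over $\F_p$, provided that inverses modulo $p$ are available.
\end{enumerate}
\end{proposition}

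Consequently, we can compute in $\NC$ the valuation of a rational number, and also products, powers, characteristic polynomials and inverses of matrices over $A_\Q$. We use these facts without further reference. A composition of polylogarithmically many $\NC$ stages is in $\NC$ if all intermediate results have size bounded by one fixed polynomial.

If $p$ is polynomially bounded, inverses modulo $p$ are found by search. If $bc\equiv1\pmod p$, then $c\sum_{j<P}(1-bc)^j$ is an inverse of $b$ modulo $p^P$. Hence, given inverses modulo $p$, a rational number of valuation at least $-\lambda$ can be replaced in $\NC$ by the element of $p^{-\lambda}\Z\cap[0,p^P)$ congruent to it modulo $p^P$. We call this \emph{truncation}.

\section{A general enlargement theorem for orders}
\label{sec:enlarge}

In this section, we introduce the iteration and estimate the effect of one step. We work over a totally ramified extension $L=\Q_p(\pi)$ of degree $e$ with uniformizer $\pi$, chosen as follows.

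$\bullet$ If $p>n$, then $e=n^3$ and $\pi^e=p$.

$\bullet$ If $p\le n$, then $\pi+1$ is a primitive $p^h$-th root of unity, where $h$ is the least integer with $p^h\ge60n^8$. Thus $e=(p-1)p^{h-1}<60n^9$.

In both cases $[\Q(\pi):\Q]=e$ and $\oo_L=\Z_p[\pi]$. We put
\[
\varepsilon=\frac1{20n^3}.
\]

\begin{definition}
An \emph{order} is a ring $R$ with $\oo_L[x]\subset R\subset\cM_L$. For $y\in A_\Omega$, we denote by $\nu_R(y)$ the least valuation of a coordinate of $y$ in an $\oo_L$-basis of $R$.
\end{definition}

This number does not depend on the basis, and it does not decrease when $R$ is enlarged. We have $R=\{y\in A_L:\nu_R(y)\ge0\}$. For $y,z\in A_\Omega$, $c\in\Omega$ and $\alpha\in\cZ$,
\begin{equation}\label{eq:nu}
\begin{aligned}
\nu_R(y+z)&\ge\min\{\nu_R(y),\nu_R(z)\}, &\quad \nu_R(cy)&=v(c)+\nu_R(y),\\
\nu_R(yz)&\ge\nu_R(y)+\nu_R(z), &\quad \nu_R(y)&\le v(y(\alpha)).
\end{aligned}
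\end{equation}
The group $\Gal(\Omega/L)$ acts on $A_\Omega=\Omega[x]/(f)$ through the coefficients, by ring automorphisms which preserve $\nu_R$.

\begin{definition}\label{def:T}
Let $p\le n$ and let $R$ be an order. For a power $Q\ge p$ of $p$ and an integer $s\ge1$ with $sQ\le e$, put
\[
I_{Q,s}=\{y\in R:y^Q\in\pi^{sQ}R\}.
\]
We denote by $TR$ the ring generated by $R$ and all the sets $\pi^{-s}I_{Q,s}$.
\end{definition}

The adjoined elements have a power in $R$, so $TR$ is an order. Since $\pi^{sQ}$ divides $p$, the set $I_{Q,s}$ is an ideal of $R$ containing $pR$.

The operator $T$ adjoins only elements defined over $L$, whereas the elements we want to follow are defined over $L'=L(\cZ)$. The next lemma allows us to pass from one field to the other. It is an explicit version of Tate's estimate \cite[\S3]{Tat67}; for the integral formula in its proof, see also \cite{CG96}. What matters here is that a field $L$ of polynomial degree suffices, although $[L':L]$ may be exponentially large.

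\begin{lemma}\label{lem:different}
If $p\le n$, then $v(\Diff_{L'/L})+2/e\le\varepsilon$.
\end{lemma}

\begin{proof}
Let $G=\Gal(L'/\Q_p)$, and let $K$ be the fixed field of a subgroup $G'$. By Proposition~\ref{prop:serre}(i) and (iii), and the change of variable $du=|G_t|\,dt/|G_0|$ which defines the upper numbering,
\begin{equation}\label{eq:integral}
v(\Diff_{K/\Q_p})=\int_{-1}^\infty\frac{|G_t|-|G_t\cap G'|}{|G_0|}\,dt
=\int_{-1}^\infty\Bigl(1-\frac1{[G^u:G^u\cap G']}\Bigr)du .
\end{equation}
Take $K=\Q_p(\alpha)$ with $\alpha\in\cZ$. If $G^u$ does not fix $\alpha$, then the last integrand is at least $1/2$ on $(-1,u]$. By Proposition~\ref{prop:serre}(ii), this forces $u<u_0$, where $u_0=1+2\log_pn$.

Thus, for $u\ge u_0$, the group $G^u$ fixes $\cZ$ pointwise, and therefore maps isomorphically onto $\Gal(L/\Q_p)^u$. By Proposition~\ref{prop:serre}(v), the latter group has order at least $p^{h-u-2}$ for all $u>-1$. Subtracting \eqref{eq:integral} for $K=L$ from \eqref{eq:integral} for $K=L'$, we get
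\[
v(\Diff_{L'/L})=\int_{-1}^{u_0}\Bigl(\frac1{|\Gal(L/\Q_p)^u|}-\frac1{|G^u|}\Bigr)du
\le\frac{p^{u_0+2-h}}{\ln p}\le\frac{2n^5}{p^h}.
\]
Finally, $2/e\le4/p^h$ and $(2n^5+4)/p^h\le3n^5/(60n^8)=\varepsilon$.
\end{proof}

The following theorem is the only property of $T$, apart from $R\subset TR$, that the convergence proof requires.

\begin{theorem}\label{thm:enlarge}
Let $p\le n$, let $R$ be an order, and let $Q\ge p$ be a power of $p$. Suppose that $y\in A_{L'}$ and real numbers $a,\eta$ satisfy
\[
0\le Q\eta\le1,\qquad \nu_R(y)\ge a,\qquad \nu_R(y^Q)\ge Q(a+\eta).
\]
Then $\nu_{TR}(y)\ge a+\eta-\varepsilon$.
\end{theorem}

\begin{proof}
Put $b=\lfloor ea\rfloor$ and $s=\lfloor e\eta\rfloor$. If $s=0$, then $\eta<1/e\le\varepsilon$ and there is nothing to prove. Let $s\ge1$. We have $sQ\le e$, and $z=\pi^{-b}y$ satisfies
\[
\nu_R(z)\ge0,\qquad \nu_R(z^Q)\ge sQ/e .
\]
Let $(\omega_i)$ be an $\oo_L$-basis of $\oo_{L'}$, and let $(\omega_i^*)$ be the dual basis for the trace form. Then $v(\omega_i^*)\ge-v(\Diff_{L'/L})$ and
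\[
z=\sum_i\omega_i^*z_i,\qquad\text{where}\quad z_i=\sum_{\sigma\in\Gal(L'/L)}\sigma(\omega_iz).
\]
Each $z_i$ lies in $A_L$ and has $\nu_R(z_i)\ge0$, so $z_i\in R$. The difference between $z_i^Q$ and $\sum_\sigma\sigma(\omega_i^Qz^Q)$ is $p$ times an integer polynomial in the elements $\sigma(\omega_iz)$. Hence
\[
\nu_R(z_i^Q)\ge\min\{1,sQ/e\}=sQ/e,
\]
that is, $z_i\in I_{Q,s}$. It follows that $\nu_{TR}(z_i)\ge s/e$, and so
\[
\nu_{TR}(y)\ge\frac{b+s}e-v(\Diff_{L'/L})\ge a+\eta-\frac2e-v(\Diff_{L'/L}).
\]
Lemma~\ref{lem:different} completes the proof.
\end{proof}

\section{Some inequalities for polynomials over $\Omega$}
\label{sec:ineq}

In this section, we produce the relations to which Theorem~\ref{thm:enlarge} will be applied. The first lemma says that a polynomial whose derivatives have no zeros near its own zeros has degree a power of $p$ and small intermediate coefficients.

\begin{lemma}\label{lem:coeff}
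Let $H=\sum_lb_lt^l\in\Omega[t]$ be monic of degree $Q\ge2$, and let $s<\rho$ be rational numbers. Suppose that all zeros of $H$ have valuation at least $\rho$, and that all zeros of $H^{[1]},\dots,H^{[Q-1]}$ have valuation at most $s$. Put $\eta=(\rho-s)/2$. Then $Q$ is a power of $p$, $Q\eta\le1$, and
\begin{equation}\label{eq:coeff}
v(b_l)+la\ge Q(a+\eta)\qquad\text{for } 1\le l<Q \text{ and } a\le s .
\end{equation}
\end{lemma}

\begin{proof}
The assumption on $H$ gives $v(b_j)\ge(Q-j)\rho$. Applying Proposition~\ref{prop:newton} to $H^{[j]}$, we obtain for $1\le j<Q$ and $j\le l\le Q$
\begin{equation}\label{eq:basic}
v\Bigl(\binom lj\Bigr)+v(b_l)+ls\ge v(b_j)+js\ge Qs+2(Q-j)\eta .
\end{equation}
For $l=Q$ this reads $v\bigl(\binom Qj\bigr)\ge2(Q-j)\eta>0$. By Proposition~\ref{prop:binomial}, $Q$ is a power of $p$, and the choice $j=Q/p$ yields $1\ge Q\eta$.

For $1\le l<Q$, take $j=p^{v(l)}\le Q/2$. Then $\binom lj$ is a unit, and \eqref{eq:basic} gives \eqref{eq:coeff} for $a=s$. The case $a<s$ follows because $l<Q$.
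\end{proof}

\begin{definition}\label{def:chain}
Let $\alpha\in\cZ$ and $r\in\cG_+$. The \emph{chain} of $(\alpha,r)$ consists of numbers $r_i$ and monic polynomials $H_i\in\Omega[t]$ of degrees $m_i\ge1$, for $0\le i\le k$. It starts with
\[
r_0=r,\qquad H_0=W_r(f(\alpha+t)).
\]
If $m_i=1$, we put $r_{i+1}=r_i$ and $H_{i+1}=H_i$. If $m_i\ge2$, we take the lexicographically largest pair $(s,j)$ such that
\begin{equation}\label{eq:pair}
s\le r_i,\qquad 1\le j<m_i,\qquad w_s(H_i^{[j]})\ge1,
\end{equation}
and we put $r_{i+1}=s$ and $H_{i+1}=W_s(H_i^{[j]})$.
\end{definition}

The largest pair exists because $H_i^{[j]}$ has degree $m_i-j\ge1$. Its first component is the minimum of $r_i$ and the largest valuation of a zero of one of these derivatives. Note that $m_0=|\Gamma(\alpha,r)|$ and that all zeros of $H_i$ have valuation at least $r_i$. If $r_{i+1}\le s<r_i$, then Lemma~\ref{lem:coeff} applies to $H_i$ with $\rho=r_i$.

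\begin{lemma}\label{lem:chain}
The chain of $(\alpha,r)$ has the following properties.
\begin{enumerate}[(i)]
\item For $\sigma\in\Gal(\Omega/\Q_p)$, the chain of $(\sigma\alpha,r)$ consists of the numbers $r_i$ and the polynomials $\sigma H_i$. In particular, $H_i\in\Q_p(\alpha)[t]$.
\item The numbers $r_i$ and the polynomials $H_i(t-\alpha)$ do not change when $\alpha$ is replaced by another element of $\Gamma(\alpha,r)$.
\item We have $m_k=1$ and $r_k\ge r-2$, and all $r_i$ belong to $\cG$.
\item If $p>n$, then $m_1=1$ and $r_1=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i) holds because $\sigma$ preserves $v$. Claim (ii) follows by induction on $i$, since for $s\le r$ the disk $\{z:v(z-\alpha)\ge s\}$ is the same for all elements of $\Gamma(\alpha,r)$.

Let $m_i\ge2$ and let $(s,j)$ be the chosen pair. Clearly $w=m_{i+1}\le m_i-j$. We show that $w$ is a power of $p$. Otherwise put $q=p^{v(w)}$ and $j'=w-q\ge1$. As $\binom w{j'}$ is a unit, Proposition~\ref{prop:newton} gives $w_s\bigl((H_i^{[j]})^{[j']}\bigr)=q\ge1$. This polynomial is a nonzero constant multiple of $H_i^{[j+j']}$, and $j+j'<m_i$. This contradicts the choice of $j$.

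Therefore $m_1,m_2,\dots$ are powers of $p$ smaller than $n$, and they decrease strictly until they reach $1$. Since $2^{k-1}>n/2$, we get $m_k=1$. If $r_{i+1}<r_i$, then by Lemma~\ref{lem:coeff} the degree $m_i\ge2$ is a power of $p$ and $r_i-r_{i+1}\le2/m_i$. These degrees are distinct, so $r-r_k\le2(1/2+1/4+\cdots)=2$. Each $r_i$ is either $r$ or the valuation of an element of degree at most $n$ over $\Q_p(\alpha)$. This proves (iii). Claim (iv) follows from the same facts, since for $p>n$ no power of $p$ lies in $[2,n]$.
\end{proof}

\begin{example}
Let $f=x^p-p$ and $r=r(\cZ)=\frac1p+\frac1{p-1}$. Then $H_0=(t+\alpha)^p-p$ and $H_0^{[j]}=\binom pj(t+\alpha)^{p-j}$. Hence $r_1=1/p<r$ and $H_1=t+\alpha$. This shows that the assumption $p>n$ in Lemma~\ref{lem:chain}(iv) cannot be weakened to $p\ge n$. For $p=2$, the inequality $Q\eta\le1$ of Lemma~\ref{lem:coeff} becomes an equality.
\end{example}

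The last lemma of this section allows us to compute chains with finite precision.

\begin{lemma}\label{lem:stable}
Let $H,\widetilde H\in\Omega[t]$ be monic of the same degree, at most $n$, and let $s\in\cG$. Put $\Delta=n(\delta+2)$. If $H\equiv\widetilde H\pmod{p^P}$ for an integer $P>3\Delta$, then
\[
w_s(H)=w_s(\widetilde H)\quad\text{and}\quad W_s(H)\equiv W_s(\widetilde H)\pmod{p^{P-3\Delta}} .
\]
\end{lemma}

\begin{proof}
Choose $\rho\in\Omega$ with $v(\rho)=s$, and let $c$ be a coefficient of $H(\rho t)$ of least valuation. Then $v(c)\le\Delta$. The polynomials $H(\rho t)/c$ and $\widetilde H(\rho t)/c$ are congruent modulo $p^{P'}$, where $P'=P-2\Delta>0$. So both are integral and have the same nonzero reduction. By Proposition~\ref{prop:newton}, $w_s(H)=w_s(\widetilde H)=w$, say.

Write these two polynomials as $WU$ and $\widetilde W\widetilde U$, where $W,\widetilde W\in\oo_\Omega[t]$ are monic of degree $w$, and $U,\widetilde U\in\oo_\Omega[t]$ reduce to nonzero constants. In the ring $\oo_\Omega[t]/(W,p^{P'})$ we have $\widetilde W\widetilde U=0$, and $\widetilde U$ is a unit plus a nilpotent element. Hence $\widetilde W-W$ vanishes in this ring. Its degree is less than $w$, so $\widetilde W\equiv W\pmod{p^{P'}}$. Passing back to $W_s(H)=\rho^wW(t/\rho)$ lowers the precision by at most $\Delta$.
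\end{proof}

\section{Convergence of the iterative process}
\label{sec:conv}

In this section, we show that a polylogarithmic number of iterations of $T$ determines $\cM$. For $r\in\cG_+$, $1\le m\le n$ and $0\le i\le k$, define functions on $\cZ$ by
\begin{equation}\label{eq:generators}
\chi_{r,m}(\alpha)=\begin{cases}1&\text{if }|\Gamma(\alpha,r)|=m,\\0&\text{otherwise,}\end{cases}
\qquad
g_{r,i}(\alpha)=\pi^{-\lfloor em_ir_i\rfloor}H_i(0),
\end{equation}
where $r_i,m_i,H_i$ are taken from the chain of $(\alpha,r)$. By Lemma~\ref{lem:chain}(i), these functions belong to $A_L$. Since $v(H_i(0))\ge m_ir_i$, they belong to $\cM_L$.

\begin{definition}
The \emph{initial order} $R_0$ is the ring generated by $\oo_L[x]$ and the functions \eqref{eq:generators}. A cluster $\Gamma$ is \emph{separated} in an order $R$ if $\nu_R(\one_\Gamma)\ge-3\varepsilon$.
\end{definition}

\begin{lemma}\label{lem:child}
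Let $\Gamma'$ be a child of a cluster $\Gamma$ of depth $r$, and let $\xi\in\Omega$ satisfy $v(\beta-\xi)\ge r$ for all $\beta\in\Gamma$. Then there are $c_l\in\Omega$ with $v(c_l)\ge-lr$ such that
\[
\one_{\Gamma'}=\sum_{l=0}^{n-1}c_l\,\one_\Gamma\,(x-\xi)^l .
\]
\end{lemma}

\begin{proof}
Choose $\rho\in\Omega$ with $v(\rho)=r$, and put $u_\beta=(\beta-\xi)/\rho\in\oo_\Omega$. The monic polynomials $\prod_{\beta\in\Gamma'}(t-u_\beta)$ and $\prod_{\beta\in\Gamma\setminus\Gamma'}(t-u_\beta)$ have a unit resultant. So some polynomial in $\oo_\Omega[t]$ of degree less than $|\Gamma|$ is congruent to $1$ modulo the first and to $0$ modulo the second. Substitute $t=(x-\xi)/\rho$ in it and multiply by $\one_\Gamma$.
\end{proof}

The next lemma contains the basic contraction estimate.

\begin{lemma}\label{lem:contraction}
Let $p\le n$, let $\Gamma$ be a cluster of depth $r$ with $|\Gamma|\ge2$, and let $\alpha\in\Gamma$. For an order $R$, put
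\[
E(R)=r-\nu_R\bigl(\one_\Gamma\,(x-\alpha)\bigr).
\]
If $R\supset R_0$ and $\Gamma$ is separated in $R$, then $0\le E(R)\le3$ and
\begin{equation}\label{eq:contraction}
E(TR)\le\Bigl(1-\frac1{2k}\Bigr)E(R)+5\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
Put $y=\one_\Gamma\,(x-\alpha)\in A_{L'}$. Some value of $y$ has valuation $r$, so $E(R)\ge0$ by \eqref{eq:nu}. Consider the chain of $(\alpha,r)$ and write $H_i=\sum_lb_{i,l}t^l$. By Lemma~\ref{lem:chain}(ii), the function $H_i(x-\alpha)$ coincides on $\Gamma$ with $\pi^{\lfloor em_ir_i\rfloor}g_{r,i}$. Hence
\[
\sum_{l=1}^{m_i}b_{i,l}\,y^l=\one_\Gamma\bigl(\pi^{\lfloor em_ir_i\rfloor}g_{r,i}-b_{i,0}\bigr).
\]
Since $g_{r,i}\in R$, $v(b_{i,0})\ge m_ir_i$ and $1/e\le\varepsilon$, we obtain
\begin{equation}\label{eq:relation}
\nu_R\Bigl(\sum_{l=1}^{m_i}b_{i,l}\,y^l\Bigr)\ge m_ir_i-4\varepsilon\qquad(0\le i\le k).
\end{equation}
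For $i=k$ this says $\nu_R(y)\ge r_k-4\varepsilon$. By Lemma~\ref{lem:chain}(iii), $E(R)\le2+4\varepsilon\le3$.

Put $\tau=\max\{\nu_R(y),r_k\}$ and $a=\tau-4\varepsilon$. Then
\[
\nu_R(y)\ge a\quad\text{and}\quad 0\le r-\tau\le E(R).
\]
If $\tau=r$, then $E(TR)\le E(R)\le4\varepsilon$ and \eqref{eq:contraction} holds. Suppose that $\tau<r$. The $k$ intervals $[r_{i+1},r_i]$ cover $[\tau,r]$. So there is an index $i$ for which $s=\max\{\tau,r_{i+1}\}$ satisfies
\[
\eta:=\frac{r_i-s}2\ge\frac{r-\tau}{2k}>0 .
\]
We apply Lemma~\ref{lem:coeff} to $H_i$ with $\rho=r_i$. It shows that $Q=m_i\ge2$ is a power of $p$ and that $Q\eta\le1$. As $a\le s$, it also gives
\[
\nu_R(b_{i,l}\,y^l)\ge v(b_{i,l})+la\ge Q(a+\eta)\qquad(1\le l<Q).
\]
The right side of \eqref{eq:relation} is at least $Q(r_i-4\varepsilon)\ge Q(a+\eta)$. Since $b_{i,Q}=1$, we conclude that $\nu_R(y^Q)\ge Q(a+\eta)$. Theorem~\ref{thm:enlarge} now yields $\nu_{TR}(y)\ge\tau+\eta-5\varepsilon$. Therefore
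\[
E(TR)\le r-\tau-\eta+5\varepsilon\le\Bigl(1-\frac1{2k}\Bigr)(r-\tau)+5\varepsilon,
\]
which implies \eqref{eq:contraction}.
\end{proof}

We put
\[
J_1=\lceil2k\ln(3/\varepsilon)\rceil,\qquad J_2=\lceil\log_2(1/\varepsilon)\rceil,\qquad J=J_1+J_2=O(\log^2n).
\]

\begin{lemma}\label{lem:level}
Let $p\le n$ and let $R\supset R_0$ be an order. If a cluster $\Gamma$ with $|\Gamma|\ge2$ is separated in $R$, then every child $\Gamma'$ of $\Gamma$ is separated in $T^JR$.
\end{lemma}

\begin{proof}
The cluster $\Gamma$ remains separated in every larger order, so we can iterate \eqref{eq:contraction}. For $R'=T^{J_1}R$ we get
\[
E(R')\le3\Bigl(1-\frac1{2k}\Bigr)^{J_1}+10k\varepsilon\le11k\varepsilon .
\]
For an order $S$, put $d(S)=-\nu_S(\one_{\Gamma'})\ge0$. By Lemma~\ref{lem:child} with $\xi=\alpha$, and since $k\le n$,
\[
d(R')\le\max\{3\varepsilon,(n-1)E(R')\}\le11n^2\varepsilon\le1/n\le1/p .
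\]
Now let $S\supset R'$ and $d=d(S)\le1/p$. As $\one_{\Gamma'}^p=\one_{\Gamma'}$ and $-d\ge-pd/2$, Theorem~\ref{thm:enlarge} applies with $y=\one_{\Gamma'}$, $Q=p$, $a=-d$ and $\eta=d/2$. It gives $d(TS)\le d(S)/2+\varepsilon$. Hence $d(T^{J_2}R')\le2^{-J_2}+2\varepsilon\le3\varepsilon$.
\end{proof}

We can now prove the convergence theorem. Its bound on the number of steps does not depend on $\delta$.

\begin{theorem}\label{thm:conv}
Let $R=R_0$ if $p>n$, and let $R=T^{(k-1)J}R_0$ if $p\le n$. Put $\kappa=\lceil e/n\rceil-1$. Then
\begin{equation}\label{eq:M}
\cM=\{y\in A_{\Q_p}:\pi^\kappa y\in R\}.
\end{equation}
\end{theorem}

\begin{proof}
We first prove that
\begin{equation}\label{eq:singletons}
\nu_R(\one_{\{\alpha\}})>-1/n\qquad\text{for all }\alpha\in\cZ .
\end{equation}

\emph{Case $p>n$.} Let $\Gamma'$ be a child of a cluster $\Gamma$ of depth $r$. By Lemma~\ref{lem:chain}(ii) and (iv), there is $\xi\in\Omega$ such that $v(\beta-\xi)\ge r$ for all $\beta\in\Gamma$ and $x-\xi=\pi^{\lfloor er\rfloor}g_{r,1}$ on $\Gamma$. Lemma~\ref{lem:child} gives $\nu_R(\one_{\Gamma'})\ge\nu_R(\one_\Gamma)-n/e$. A singleton is reached from $\cZ$ in at most $n-1$ such steps, and $(n-1)n/e<1/n$.

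\emph{Case $p\le n$.} We show by induction on $j\ge0$ that every cluster $\Gamma$ with $|\Gamma|>n/2^{j+1}$ is separated in $T^{jJ}R_0$. Let $\Gamma_1$ be the largest cluster such that $\Gamma\subset\Gamma_1$ and $|\Gamma_1|<2|\Gamma|$. For $\beta\in\Gamma_1\setminus\Gamma$, the cluster $\Gamma(\beta,r(\Gamma))$ is contained in $\Gamma_1\setminus\Gamma$, so it has fewer than $|\Gamma|$ elements. Hence
\[
\one_\Gamma=\one_{\Gamma_1}\,\chi_{r(\Gamma),|\Gamma|},
\]
and it suffices to prove that $\Gamma_1$ is separated. This is clear if $\Gamma_1=\cZ$, which is always the case for $j=0$. Otherwise $\Gamma_1$ is a child of a cluster with at least $2|\Gamma|>n/2^j$ elements. That cluster is separated in $T^{(j-1)J}R_0$, and Lemma~\ref{lem:level} completes the induction. Since $n/2^k<1$ and $3\varepsilon<1/n$, the case $j=k-1$ gives \eqref{eq:singletons}.

On $A_L$ the finite values of $\nu_R$ lie in $\frac1e\Z$. So the right side of \eqref{eq:M} consists of the $y\in A_{\Q_p}$ with $\nu_R(y)>-1/n$. If $y\in\cM$, then $y=\sum_\alpha y(\alpha)\one_{\{\alpha\}}$ has this property by \eqref{eq:singletons}. Conversely, $\nu_R(y)>-1/n$ implies $v(y(\alpha))>-1/n$ for all $\alpha$. Since $y(\alpha)$ has degree at most $n$ over $\Q_p$, this forces $v(y(\alpha))\ge0$.
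\end{proof}

\section{Parallel computation of maximal orders}
\label{sec:parallel}

In this section, we show that each step of Theorem~\ref{thm:conv} can be performed in $\NC$. We start with linear algebra over $\Z_p$. The first lemma adapts Mulmuley's use of an auxiliary variable \cite{Mul87}.

\begin{lemma}\label{lem:select}
Given $p$ and row vectors $a_1,\dots,a_m$ which span $\Q^D$, one can select among them in $\NC$ a basis of their $\Z_p$-span $\Lambda$.
\end{lemma}

\begin{proof}
After clearing denominators, we may assume that $a_i\in\Z^D$. For a set $S$ of $D$ indices, let $d_S$ be the corresponding determinant, and put $\omega(S)=\sum_{i\in S}i$ and $\mu=\min_Sv(d_S)$. By Nakayama's lemma, $v(d_S)=\mu$ holds exactly when $S$ indexes a basis of $\Lambda$, or equivalently a basis of $\Lambda/p\Lambda$. These sets are the bases of a matroid whose elements $i$ have distinct weights. So exactly one of them, say $S^*$, minimizes $\omega$. By the Cauchy--Binet formula,
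\[
\Phi(t)=\det\Bigl(\sum_it^ia_i^{\mathsf T}a_i\Bigr)=\sum_Sd_S^2\,t^{\omega(S)} .
\]
Thus $2\mu$ is the least valuation of a coefficient of $\Phi$, and $\omega(S^*)$ is the least exponent at which it occurs. Let $\Phi_j$ be the same determinant with $a_j$ omitted. Then $j\in S^*$ if and only if the coefficient of $t^{\omega(S^*)}$ in $\Phi_j$ is divisible by $p^{2\mu+1}$. All these determinants are computed in parallel.
\end{proof}

Put $D=ne$. We identify $A_L$ with $\Q_p^D$ and $A_{\Q(\pi)}$ with $\Q^D$ by means of the basis $x^i\pi^j$. By \eqref{eq:delta}, every order lies between $\Z_p^D$ and $p^{-\delta}\Z_p^D$. We store an order as a $\Z_p$-basis with coordinates in $p^{-\delta}\Z\cap[0,1]$. Its size is then bounded by a fixed polynomial.

\begin{lemma}\label{lem:orders}
The following problems are in $\NC$.
\begin{enumerate}[(i)]
\item Given elements of $A_{\Q(\pi)}\cap\cM_L$, find the least order containing them.
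\item Given $p\le n$ and an order $R$, find $TR$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $R$ be the required order, and let $\Lambda$ be the $\Z_p$-span of the given elements and the unit vectors. Multiply each given vector by the part of its denominator prime to $p$, and reduce the result modulo $\Z^D$. This does not change $\Lambda$, and Lemma~\ref{lem:select} then gives a basis of $\Lambda$ of the required form. The same procedure, applied to the pairwise products of basis elements, yields $\Lambda^2,\Lambda^4,\dots$ in turn. The images of $\Lambda\subset\Lambda^2\subset\Lambda^3\subset\cdots$ in $R/pR$ increase strictly until they fill this $D$-dimensional space. By Nakayama's lemma $\Lambda^D=R$, so $\lceil\log_2D\rceil$ squarings suffice.

(ii) Let $(b_i)$ be the stored basis of $R$. For $c_i\in\Z_p$, the elements $(\sum c_ib_i)^Q$ and $\sum c_ib_i^Q$ agree modulo $pR$. So $I_{Q,s}/pR$ is found by solving a linear system over $\F_p$. We do this for all pairs $(Q,s)$ in parallel, lift bases of the solution spaces to $R$ and multiply them by $\pi^{-s}$. Since $\pi^{-s}pR\subset R$, it remains to apply (i) to these elements and the $b_i$.
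\end{proof}

To find $R_0$, we must compute the chains of all zeros without knowing any zero. For an integer $P\ge1$, put
\[
\theta_P(z)=\bigl(1+p^Pz^{2n^2P}\bigr)^{-1}.
\]
Let $z\in\Omega$ have degree at most $n^2$ over $\Q_p$. Then either $v(z)\ge0$ or $v(z)\le-1/n^2$. Hence $\theta_P(z)$ is defined, and
\begin{equation}\label{eq:theta}
\theta_P(z)\equiv\begin{cases}1&\text{if }v(z)\ge0,\\0&\text{if }v(z)<0\end{cases}\pmod{p^P}.
\end{equation}

We say that $z\in A_\Q$ \emph{represents} a set $U\subset\cZ$ if $z\equiv\one_U\pmod p$. The following three operations are in $\NC$.

$\bullet$ \emph{Test.} For $y\in A_\Q$, the element $\theta_1(y)$ represents $\{\alpha:v(y(\alpha))\ge0\}$.

$\bullet$ \emph{Boolean operations.} A complement is represented by $1-z$, and an intersection of polynomially many sets is represented by a product.

$\bullet$ \emph{Gluing.} Let the elements $z_j$ represent disjoint sets $U_j$, and let $y_j\in A_\Q$ have coefficients of valuation at least $-\lambda$, where $\lambda\ge0$. By \eqref{eq:theta},
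\[
\sum_j\theta_{P+\lambda}\Bigl(\frac{z_j-1}p\Bigr)y_j\equiv\sum_j\one_{U_j}y_j\pmod{p^P}.
\]
Here $\lambda$ is bounded by the size of the $y_j$, so the left side is computed in $\NC$.

For $F\in A_\Q[t]$, let $F_\alpha\in\Omega[t]$ be the polynomial obtained by evaluating the coefficients at $\alpha$. The next proof uses a $p$-adic form of the approximate spectral projectors of numerical linear algebra (see \cite{BDG97}).

\begin{lemma}\label{lem:slope}
Given a monic $F\in A_\Q[t]$ of degree $d$ with $1\le d\le n$, a number $s\in\cG$ and a precision $P$, one can compute in $\NC$ representatives of the sets $U_w=\{\alpha:w_s(F_\alpha)=w\}$, and a polynomial $V\in A_\Q[t]$ such that $V_\alpha\equiv W_s(F_\alpha)\pmod{p^P}$ for all $\alpha\in\cZ$.
\end{lemma}

\begin{proof}
Let $C$ be the companion matrix of $F$, and let $b$ be the denominator of $s$. Choose an integer $\lambda\ge0$ such that the rational coefficients of $F$ have valuation at least $-\lambda$. Then so do the zeros $\gamma$ of each $F_\alpha$. These zeros have degree at most $n^2$ over $\Q_p$. Put $P'=P+n\lambda+n$ and
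\[
\Theta=\theta_{P'}\bigl(p^{-bs}C^b\bigr).
\]
The matrix inverted here is invertible at every $\alpha$, hence invertible over $A_\Q$. At $\alpha$, the eigenvalues of $\Theta$ are $\theta_{P'}(p^{-bs}\gamma^b)$. By \eqref{eq:theta}, they are congruent modulo $p^{P'}$ to $1$ if $v(\gamma)\ge s$ and to $0$ otherwise. The integers $0,\dots,n$ are distinct modulo $p^n$. So $U_w$ is obtained by a test on $p^{-n}(\tr\Theta-w)$.

The eigenvalues of $C\Theta$ are $\gamma\,\theta_{P'}(p^{-bs}\gamma^b)$. Thus, at $\alpha\in U_w$, the characteristic polynomial of $C\Theta$ is congruent to $t^{d-w}W_s(F_\alpha)$ modulo $p^{P'-n\lambda}$. For each $w$ we take its Euclidean quotient by $t^{d-w}$, and we glue these quotients along the sets $U_w$.
\end{proof}

\begin{lemma}\label{lem:R0}
The order $R_0$ can be computed in $\NC$.
\end{lemma}

\begin{proof}
We treat all $r\in\cG_+$ in parallel. Fix $r$, and regard $r_i$, $m_i$ and $H_i$ as functions of $\alpha$. With $\Delta$ as in Lemma~\ref{lem:stable}, put
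\[
B=3\Delta+n,\qquad P_i=\delta+(k+1-i)B .
\]
At stage $i$ we compute representatives of the sets
\[
U_{i,m,s}=\{\alpha:m_i=m,\ r_i=s\}\qquad(1\le m\le n,\ s\in\cG),
\]
and a polynomial $\widetilde H_i\in A_\Q[t]$ which is congruent to $H_i$ modulo $p^{P_i}$ at every $\alpha$. Stage $0$ is Lemma~\ref{lem:slope} for $F=f(x+t)$ and $s=r$.

Suppose that stage $i<k$ is complete. For $1\le j<m\le n$, let $F_m$ be $t^m$ plus the terms of $\widetilde H_i$ of degree less than $m$, and put $F_{m,j}=F_m^{[j]}/\binom mj$. This polynomial is monic. Wherever $m_i=m$, it is congruent to $H_i^{[j]}/\binom mj$ modulo $p^{P_i-n}$. We apply Lemma~\ref{lem:slope} to all $F_{m,j}$ and all $s\in\cG$, with precision $P_{i+1}$. By Lemma~\ref{lem:stable}, wherever $m_i=m$ this gives $w_s(H_i^{[j]})$ exactly and $W_s(H_i^{[j]})$ modulo $p^{P_{i+1}}$.

By Lemma~\ref{lem:chain}(iii), the largest pair $(s,j)$ satisfying \eqref{eq:pair} has $s\in\cG$. So the set on which $m_i$, this pair and $m_{i+1}$ take prescribed values is obtained by a bounded number of layers of Boolean operations. Unions of these sets and of the sets $U_{i,1,s}$ give the sets $U_{i+1,m,s}$. Gluing the corresponding polynomials, and keeping $\widetilde H_i$ where $m_i=1$, we obtain $\widetilde H_{i+1}$.

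It remains to bound the sizes and to form the generators. If $p>n$, the chains are constant from $i=1$ on by Lemma~\ref{lem:chain}(iv), so only two stages are needed. If $p\le n$, we truncate after each stage, the representatives modulo $p$ and $\widetilde H_i$ modulo $p^{P_i}$. The coefficients of $H_i$ have valuation at least $-2n$, because $r_i\ge-2$. By \eqref{eq:delta}, all rational numbers to be truncated have valuation at least $-2n-\delta$. So the sizes stay below a fixed polynomial.

Gluing now gives $\chi_{r,m}=\one_{U_{0,m,r}}$ modulo $p^\delta$, and $\one_{U_{i,m,s}}H_i(0)$ modulo $p^{\delta+B}$. We multiply the latter by $\pi^{-\lfloor ems\rfloor}$ and sum over $m$ and $s$. As $ms\le B$, this gives $g_{r,i}$ modulo $p^\delta$. By \eqref{eq:delta}, these approximations differ from the functions \eqref{eq:generators} by elements of $\oo_L[x]$. Hence Lemma~\ref{lem:orders}(i), applied to them, returns exactly $R_0$.
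\end{proof}

This brings us to the first main result of the paper.

\begin{theorem}\label{thm:basis}
Given a monic square-free polynomial $f\in\Z[x]$ and a prime $p$ in binary, a $p$-integral basis can be computed in $\NC$.
\end{theorem}

\begin{proof}
We compute $R_0$ by Lemma~\ref{lem:R0}. If $p\le n$, we then apply Lemma~\ref{lem:orders}(ii) $(k-1)J=O(\log^3n)$ times. All stored orders have size bounded by one polynomial. So the order $R$ of Theorem~\ref{thm:conv} is obtained in $\NC$.

Let $X$ be the rational $D\times n$ matrix whose columns are the coordinates of $\pi^\kappa,\pi^\kappa x,\dots,\pi^\kappa x^{n-1}$ in the basis of $R$. It has rank $n$. By \eqref{eq:M}, an element of $A_{\Q_p}$ with coefficient vector $c$ lies in $\cM$ if and only if $Xc\in\Z_p^D$. Using Lemma~\ref{lem:select}, select $n$ rows of $X$ which form a basis of the $\Z_p$-span of all rows, and let $Y$ be the resulting square matrix. The condition becomes $Yc\in\Z_p^n$. Thus the columns of $Y^{-1}$ form a $p$-integral basis.
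\end{proof}

\begin{corollary}\label{cor:integers}
Let $f$ be irreducible over $\Q$. Given $f$ and the primes whose squares divide $\disc f$, one can compute in $\NC$ the discriminant of the number field $A_\Q$ and a finite set which generates its ring of integers as a $\Z$-module.
\end{corollary}

\begin{proof}
Compute a $p$-integral basis for each given prime. Multiply each basis element by the part of its denominator prime to $p$, which makes it an algebraic integer. Together with $1,x,\dots,x^{n-1}$, these elements generate a module which agrees with the ring of integers at every prime. The $p$-part of the index of $\Z[x]$ is read from the valuation of the determinant of the $p$-integral basis. Dividing $\disc f$ by the square of the index gives the discriminant.
\end{proof}

Theorem~\ref{thm:basis} and Corollary~\ref{cor:integers} improve the known polynomial-time bounds for these problems (see Buchmann and Lenstra \cite{BL94}) to polylogarithmic parallel time. We do not claim that a $\Z$-basis can be obtained from the generating set in $\NC$.

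\section{Parallel factorization over $p$-adic fields}
\label{sec:factor}

In this section, we pass from the maximal order to the factorization \eqref{eq:factorization}. The argument combines Berlekamp's method \cite{Ber67} with the usual lifting of idempotents. The oracle in the next theorem returns the monic irreducible factors of a polynomial over $\F_p$ with their multiplicities.

\begin{theorem}\label{thm:factor}
Let a monic square-free polynomial $f\in\Z[x]$, a prime $p$ and a precision $P$ be given. Consider the problem of computing the monic irreducible factors of $f$ over $\Q_p$ modulo $p^P$, together with the ramification indices and residue degrees of the fields they define.
\begin{enumerate}[(i)]
\item \textsc{Small primes}. If $p$ is fixed or given in unary, the problem is in $\NC$.
\item \textsc{Arbitrary primes}. If $p$ is given in binary, the problem is in $\NC$ with an oracle for factorization over $\F_p$.
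\end{enumerate}
\end{theorem}

\begin{proof}
In case (ii) we may assume that $p>n$, since otherwise (i) applies. The oracle supplies inverses modulo $p$, by factoring polynomials $at-1$. In both cases, Theorem~\ref{thm:basis} and truncation give the multiplication table of $\cM/p^P\cM$.

The ring $\cM$ is the product of the valuation rings of the fields $\Q_p[x]/(f_i)$. Let $\iota_1,\dots,\iota_\ell$ be the corresponding idempotents. The algebra $\overline\cM=\cM/p\cM$ is the product of the local algebras $\iota_i\overline\cM$. We first find the images $\bar\iota_i$ in $\overline\cM$. For this we construct at most $n$ decompositions of $1$ into orthogonal idempotents, such that any two of the $\bar\iota_i$ lie under different summands in at least one decomposition.

In case (i), compute a basis of the kernel of the linear map $y\mapsto y^p-y$. This kernel is the $\F_p$-span of the $\bar\iota_i$. Each basis element $b$ gives the decomposition
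\[
1=\sum_{c\in\F_p}\bigl(1-(b-c)^{p-1}\bigr),
\]
and these decompositions have the required property.

In case (ii), let $b$ run through a basis of $\overline\cM$, and factor the characteristic polynomial of multiplication by $b$. Solving the linear systems of the Chinese remainder theorem, we get a decomposition of $1$ which groups the $\bar\iota_i$ by the minimal polynomial of $b$ in the $i$-th residue field. That polynomial determines the trace of $b$ in the residue field divided by the degree of the field. This normalized trace is defined because $p>n$. It is a linear functional on $\overline\cM$ with value $1$ at $\bar\iota_i$ and $0$ at the other $\bar\iota_j$. Two such functionals differ on some basis element, so the decompositions again have the required property.

The common refinement of two decompositions consists of the nonzero pairwise products, of which there are at most $n$. A balanced binary tree of such refinements produces $\bar\iota_1,\dots,\bar\iota_\ell$. Take arbitrary lifts and apply $\lceil\log_2P\rceil$ times the map $y\mapsto3y^2-2y^3$, which doubles the precision of an approximate idempotent. We obtain $\iota_i$ modulo $p^P\cM$.

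Put $n_i=\dim\iota_i\overline\cM=\deg f_i$. The characteristic polynomial of multiplication by $\iota_ix$ on $\cM$ is $t^{n-n_i}f_i(t)$. This gives $f_i$ modulo $p^P$.

Finally, we compute the radical of $\overline\cM$. In case (i) it is the kernel of $y\mapsto y^Q$, where $Q$ is the least power of $p$ with $Q\ge n$. In case (ii) it is the kernel of the trace form, since $p>n$. The residue degree of $f_i$ is the dimension of $\iota_i\overline\cM$ modulo its radical, and the ramification index is $n_i$ divided by the residue degree.
\end{proof}

Theorem~\ref{thm:factor} is the $p$-adic counterpart of the theorem of Neff \cite{Nef94}. It replaces the polynomial-time reductions of Chistov \cite{Chi91} and of Cantor and Gordon \cite{CG00} by a reduction of polylogarithmic depth. Removing the oracle from (ii) would put the factorization of square-free polynomials over every $\F_p$ in $\NC$, as the case $P=1$ shows.

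\begin{corollary}
For $p$ given in unary, the following problems are in $\NC$, and hence can be solved in polylogarithmic space: deciding whether $f$ is irreducible over $\Q_p$, counting the zeros of $f$ in $\Q_p$, and finding the prime ideal decomposition of $p$ in a number field $A_\Q$.
\end{corollary}

\begin{proof}
The first two answers are read from the degrees of the $f_i$. The prime ideals above $p$ correspond to the maximal ideals of $\overline\cM$. The $i$-th of them is generated by the radical and $1-\bar\iota_i$, and its exponent is the $i$-th ramification index.
\end{proof}

\begin{corollary}
Let $p$ be given in unary, and let $K=\Q_p[z]/(g)$, where $g\in\Z[z]$ is monic and irreducible over $\Q_p$. Given $g$ and a polynomial $F\in\Z[z][x]$ which is monic in $x$ and square-free over $K$, the irreducible factors of $F$ over $K$ can be computed in $\NC$ to any given precision. In particular, isomorphism of two such fields $K$ over $\Q_p$ can be decided in $\NC$.
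\end{corollary}

\begin{proof}
Let $N=\deg g\cdot\deg_xF$. For some integer $c\in[0,N^2]$, the element $\vartheta=x+cz$ generates $K[x]/(F)$ over $\Q_p$. Such a $c$ is recognized by the nonzero discriminant of the characteristic polynomial of $\vartheta$, which is a monic integer polynomial. Apply the proof of Theorem~\ref{thm:factor} to this polynomial, with its own bound $\delta$ and with precision $P+N\delta$. It gives the primitive idempotents $\iota_i$ as polynomials in $\vartheta$ with coefficients in $p^{-\delta}\Z_p$, up to errors of valuation at least $P+(N-1)\delta$.

Over $K$, the characteristic polynomial of multiplication by $\iota_ix$ is the $i$-th factor of $F$ times a known power of the variable. We therefore obtain this factor modulo $p^P$. Two fields of the same degree are isomorphic if and only if the defining polynomial of one has a linear factor over the other.
\end{proof}

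\begin{remark}
The assumptions that $f$ is monic and square-free are not restrictive. A polynomial $F\in\Z[x]$ of degree $n$ with leading coefficient $a$ is replaced by the monic polynomial $a^{n-1}F(x/a)$, and the precision is raised by $n\,v(a)$. Square-free decomposition over $\Q$ is in $\NC$ by \cite{Gat84}.
\end{remark}

\begin{remark}
For a fixed local field $\F_q((t))$, no iteration is needed, by the idea of \cite{LP03,SS09}. Let $f\in\F_q[t][x]$ be monic and separable, let $\delta\ge1$ bound the order of $\disc f$ at $t=0$, and put $S=\F_q[[t]][x]/(f)$. Let $Q$ be the least power of $p$ exceeding $n\delta$. Then $y\in t^{-\delta}S$ is integral if and only if $y^Q\in t^{-\delta}S$, and this is an $\F_p$-linear condition on $t^{-\delta}S/S$. Over $\Q_p$, the map $y\mapsto y^Q$ is additive only modulo $p$. The bound $Q\eta\le1$ of Lemma~\ref{lem:coeff} is the reason why this weaker property suffices.
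\end{remark}

\end{document}
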